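\documentclass[11pt]{amsart}
\usepackage{amssymb,enumitem,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Tor}{Tor}
\setlist[enumerate,1]{label={(\alph*)}}
\newtheorem{tm}{Theorem}[section]
\newtheorem{lm}[tm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[tm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[tm]{Remark}
\numberwithin{equation}{section}

\title{Formal groups and non-displaceability beyond Floer cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
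\begin{abstract}
We prove that a fiber of a toric moment map is not stably displaceable whenever the balancing equations of its facets can be solved in some formal group over a valuation ring. The additive group gives the fibers known from Floer theory. Other formal groups give new ones. We obtain non-displaceable Lagrangian tori in monotone open manifolds whose local symplectic cohomology vanishes over every coefficient ring. The same tori are non-displaceable in closed Fano manifolds, where their Floer cohomology vanishes for all coefficients and for all complex bulk deformations. For each prime and each height there is such a torus which our criterion detects at that height and at no lower one. The proof uses a finite dimensional action functional and Euler classes in complex cobordism.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
A compact subset $K$ of a symplectic manifold $M$ is \textbf{displaceable} if some compactly supported Hamiltonian diffeomorphism moves it off itself. It is \textbf{stably displaceable} if $K\times S^1$ is displaceable in $M\times T^*S^1$. The standard way to show that a set is neither is to find a nonzero Floer group. For general compact sets the relevant group is the local symplectic cohomology $SH^*(M|K)$. It was constructed by Groman \cite{Gr} for geometrically bounded manifolds which are monotone or Calabi--Yau, and by Varolgunes \cite{Va} for closed manifolds.

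One would like to know whether these groups account for all non-displaceability, once every choice of coefficient ring, local system and bulk deformation is allowed. The test case has been the fibers of toric moment maps. Their Floer cohomology is computed in \cite{CO,FOOO1,FOOO2}, and many of the fibers for which it vanishes are displaced in \cite{McD,ABM}. The question of whether the remaining ones can be displaced runs through these papers.

We show that the answer is negative, and we identify a source of the missing obstructions. Floer theory selects fibers by means of a system of linear equations. We prove that the addition in these equations may be replaced by an arbitrary formal group law. Already the formal group of $K$-theory produces non-displaceable tori for which the usual Floer groups vanish.

\subsection{The main result}
Let
\[
\Delta=\{u\in\R^n:\ \ell_i(u):=\langle\nu_i,u\rangle+c_i\geq0,\quad i=1,\dots,N\}
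\]
be a Delzant polyhedron with primitive inward normals $\nu_i\in\Z^n$. It may be unbounded, but we assume it has a vertex. Denote by $M_\Delta$ the associated symplectic reduction of $\C^N$, normalized so that $\ell_i=\pi|z_i|^2$. For $u$ in the interior of $\Delta$, denote by $L(u)$ the Lagrangian torus over $u$.

By a \textbf{valued field} we mean a field $\K$, of any characteristic, which is complete for a valuation $\val=-\log|\cdot|$ with values in $\R\cup\{\infty\}$. (The sign is opposite to that of \cite{Gr}.) Write $\cO$ for the valuation ring and $\fm$ for its maximal ideal. A one dimensional commutative formal group law $F$ over $\cO$ turns $\fm$ into an abelian group $\fm_F$. Multiplication by $j\in\Z$ in this group is denoted by $[j]$.

\begin{df}
The torus $L(u)$ is \textbf{$F$-balanced} if there are $e_1,\dots,e_N\in\fm$ such that
\begin{equation}\label{eqBal}
\val(e_i)=\ell_i(u)\ \text{ for all } i,\qquad \sum_{i=1}^N\nu_i\otimes e_i=0\ \text{ in }\Z^n\otimes\fm_F.
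\end{equation}
\end{df}

\begin{tm}\label{tmMain}
If $L(u)$ is $F$-balanced for some formal group law $F$ over the valuation ring of some valued field, then $L(u)$ is not stably displaceable in $M_\Delta$.
\end{tm}

For the additive group over the complex Novikov field, \eqref{eqBal} is the critical point equation of the potential $\sum_i e_i$, where $e_i$ is $T^{\ell_i(u)}$ times a holonomy and a bulk weight. This case is known \cite{FOOO2,Wo}.

\subsection{Rigidity without Floer cohomology}
Let $p$ be a prime and $d\geq p$. Let $X_{p,d}$ be the total space of $\cO(-p)\to\C P^d$ with its monotone toric symplectic form. Its moment polyhedron is
\[
\{x_0,\dots,x_d,y\geq0:\ x_0+\dots+x_d-py=d+1-p\}.
\]
Let $L_s$ be the fiber at which $x_0=\dots=x_d=s$. There we have
\[
y=y(s):=1+\frac{(d+1)(s-1)}{p},\qquad \gamma(s):=y(s)-s=\frac{(d+1-p)(s-1)}{p}.
\]
Adding the facet $y\leq Y$ gives a closed toric Fano manifold $\overline X_{p,d}$. We always take $Y>2y(s)$ for the fibers under discussion.

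Our examples are products $L=\prod_jL_{s_j}$. We consider them both in $M=\prod_jX_{p,d_j}$, which is monotone and geometrically bounded, and in $\overline M=\prod_j\overline X_{p,d_j}$. For a commutative ring $\bk$, write $\Lambda_{\bk}$ for the universal Novikov ring with $T$ inverted, and $\Lambda_{\bk,0}$ for its subring with nonnegative exponents.

\begin{df}\label{dfInv}
Such a torus $L$ is \textbf{homologically invisible} if the following hold.
\begin{enumerate}
\item\label{itSH} $SH^*(M|L;\Lambda_{\bk})=0$ for every commutative ring $\bk$, also after twisting by any homomorphism $H_2(M;\Z)\to\Lambda_{\bk,0}^\times$.
\item\label{itHF} In $\overline M$, the Floer cohomology of $L$ over $\Lambda_{\bk}$ vanishes for every $\bk$ and every local system $H_1(L;\Z)\to\Lambda_{\bk,0}^\times$.
\item\label{itBulk} In $\overline M$, the Floer cohomology of $L$ over $\Lambda_\C$ vanishes for all the bulk deformations and bounding cochains of \cite{FOOO2}.
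\end{enumerate}
\end{df}

\begin{tm}\label{tmK}
Let $p=2$, $d=4$ and $s>s'\geq3$. Then $L_s\times L_{s'}$ is homologically invisible, and it is not stably displaceable in either $M$ or $\overline M$.
\end{tm}

The formal group law used for Theorem \ref{tmK} is $x+x'+\beta xx'$, that of connective $K$-theory. Higher heights give further examples.

\begin{tm}\label{tmHeight}
For every prime $p$ and every $h\geq1$ there is a homologically invisible torus $L$ which is not stably displaceable in either $M$ or $\overline M$. It is balanced for the Honda formal group law of height $h$. If it is balanced for $F$, then the residue characteristic is $p$ and the reduction of $F$ has height at least $h$.
\end{tm}

For a single line bundle the criterion gives the complete answer.

\begin{tm}\label{tmRay}
A toric fiber of $X_{p,d}$ is non-displaceable if and only if it is $L_s$ for some $s\geq1$. For $s>1$ the torus $L_s$ is also non-displaceable in $\overline X_{p,d}$, although it has property \ref{itBulk} of Definition \ref{dfInv}.
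\end{tm}

In particular, Floer theory with complex bulk misses non-displaceable fibers already in the closed six-manifold $\overline X_{2,2}$.

We comment on earlier work and on where the ideas come from.
\begin{enumerate}[wide]
\item Non-displaceability of toric fibers was proven by several methods in \cite{CO,EP,FOOO1,FOOO2,Wo}. All of them use ordinary homology.
\item Local invariants of toric subsets are computed in \cite{Ve,DG}. Albers and Kang \cite{AK} observed that the Rabinowitz Floer homology of circle bundles in negative line bundles is richer over $\Z$ than over a field. Theorem \ref{tmRay}, which uses the additive group over a $p$-adic field, is a Lagrangian counterpart of this. Theorems \ref{tmK} and \ref{tmHeight} go beyond integer coefficients.
\item Generalized cohomology has been used to count periodic orbits and intersection points, and to study Hamiltonian loops \cite{AB,HP,AMS}. We know of no earlier example in which it proves non-displaceability of a set whose ordinary Floer groups all vanish.
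\item Generating functions with Lagrange multipliers, and their relation to monomial ideals in equivariant cohomology, are due to Givental \cite{Gi}. The composition formula we use is taken from \cite{Th,Al}. Formal group laws were applied to Borsuk--Ulam problems by Munkholm and Nakaoka \cite{MN}.
\end{enumerate}

\subsection{Organization of the paper}
In \S\ref{secOv} we state an equivariant version of Theorem \ref{tmMain} and outline its proof. The analysis is in \S\ref{secAction} and the topology is in \S\ref{secEuler}. They are combined in \S\ref{secProof}. No holomorphic curves appear up to that point. In \S\ref{secApp} we prove Theorems \ref{tmK}--\ref{tmRay}.

\section{Overview}\label{secOv}
Let $G=(S^1)^r$ act on $\C^N$ through characters $\chi_1,\dots,\chi_N\in\Z^r$. Write $\mu_i(z)=\pi|z_i|^2$ and $T(a)=\mu^{-1}(a)$ for $a\in\R^N_{>0}$. For $\chi=(j_1,\dots,j_r)$ and $x\in\fm^r$, put
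\[
[\chi](x)=[j_1]x_1+_F\dots+_F[j_r]x_r.
\]

\begin{tm}\label{tmEq}
Suppose there are $\K$, $F$ and $x\in\fm^r$ such that $\val([\chi_i](x))=a_i<\infty$ for all $i$. Then no compactly supported $G$-invariant Hamiltonian displaces $T(a)$.
\end{tm}

The hypothesis implies that every $\chi_i$ is nontrivial, and we assume this from now on. We write $\one=(1,\dots,1)$ and $|b|=\sum_i b_i$ for $b\in\R^N_{>0}$. The sup norm is $|\cdot|_\infty$.

Here is the idea. Intersections of $T(b)$ with $\varphi(T(b))$ give the critical points of a $G$-invariant function $\cA(v,\lambda)$, where $\lambda\in\R^N$ is a Lagrange multiplier. When $\lambda_i$ crosses an integer, the quadratic part of $\cA$ gains a negative direction on which $G$ acts by $\chi_i$. Meanwhile the action grows at the rate $b_i$. Let $e_i$ be the Euler class of $\chi_i$ in a complex oriented theory. Then the part of the domain above level $c$ corresponds roughly to the ideal generated by the monomials $\be^m=\prod e_i^{m_i}$ of weight $\langle b,m\rangle\geq c$.

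If there are no critical points, the gradient flow expresses a monomial in terms of monomials of much larger weight. Such a relation cannot hold at a point where the valuation of each monomial equals its weight.

Two things need care. The multiplier must range over a bounded box, and Lemma \ref{lmFlow} keeps the flow away from its boundary. Also, the $e_i$ do not form a regular sequence, so the cohomology is larger than the ideal. Lemma \ref{lmTor} bounds the discrepancy uniformly.

\section{The discrete action functional}\label{secAction}
Fix the time one map $\varphi$ of a compactly supported $G$-invariant Hamiltonian. Fix also $b\in\R^N_{>0}$ and $\delta>0$ such that
\begin{equation}\label{eqDisp}
\mu(\varphi(z))=\mu(z)\quad\Longrightarrow\quad|\mu(z)-b|_\infty>\delta.
\end{equation}
We use the real inner product $\langle\cdot,\cdot\rangle$ on $\C^N$.

\subsection{Generating functions}
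Let $\psi$ be a symplectomorphism for which $z\mapsto w=\frac12(z+\psi z)$ is a diffeomorphism. The form $\langle i(\psi z-z),dw\rangle$ is closed, so there is a function $f$ with
\[
\nabla f(w)=i(\psi z-z).
\]
If $\psi$ is compactly supported and equivariant, we take $f$ compactly supported, and it is then $G$-invariant. Subdivide the isotopy to write $\varphi=\psi_l\circ\dots\circ\psi_1$ with $C^1$-small factors of this kind. Let $f_1,\dots,f_l$ be their generating functions, and put $B=\sum_{j\leq l}\max|f_j|$.

Let $\rho_\lambda(z)=(\exp(2\pi i\lambda_1)z_1,\dots,\exp(2\pi i\lambda_N)z_N)$. Choose $k$ with $l+k$ odd. For $|\lambda|_\infty<k/2$ and $l<j\leq l+k$, put $\psi_j=\rho_{\lambda/k}$. Its generating function is
\[
f_j(w)=-\sum_{i=1}^N\tan(\pi\lambda_i/k)\,|w^{(i)}|^2,
\]
where $w^{(i)}$ is the $i$th coordinate of $w$. On $\cV=(\C^N)^{l+k}$, with indices read cyclically and $w_j=\frac12(v_j+v_{j+1})$, define
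\[
\cA(v,\lambda)=\sum_jf_j(w_j)-\frac12\sum_j\langle v_j,iv_{j+1}\rangle+\langle b,\lambda\rangle.
\]
This function is $G$-invariant. It has the form
\begin{equation}\label{eqSplit}
\cA(v,\lambda)=q_\lambda(v)+f(v)+\langle b,\lambda\rangle,\qquad|f|\leq B,
\end{equation}
where $f=\sum_{j\leq l}f_j(w_j)$ has bounded gradient and $q_\lambda$ is a Hermitian form. Note that $B$ does not depend on $k$.

\begin{lm}\label{lmCrit}
The critical points of $\cA(\cdot,\lambda)$ correspond bijectively to the fixed points $z$ of $\rho_\lambda\circ\varphi$. At such a point $\partial_\lambda\cA=b-\mu(z)$, and so $|\partial_\lambda\cA|_\infty>\delta$.
\end{lm}
\begin{proof}
Define $z_j$ by $w_j=\frac12(z_j+\psi_jz_j)$. Since $l+k$ is odd, the map $v\mapsto(z_j)$ is a diffeomorphism. We have
\[
\nabla f_j(w_j)=2i(w_j-z_j)=2i(\psi_jz_j-w_j),\qquad v_{j+1}-v_{j-1}=2(w_j-w_{j-1}).
\]
Therefore
\[
\partial_{v_j}\cA=\tfrac12\big(\nabla f_j(w_j)+\nabla f_{j-1}(w_{j-1})\big)-\tfrac i2(v_{j+1}-v_{j-1})=i(\psi_{j-1}z_{j-1}-z_j).
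\]
This gives the first claim, with $z=z_1$.

At a critical point, $\mu(z_j)=\mu(z)=\mu(\varphi(z))$ for all $j>l$. Moreover $|w_j^{(i)}|=\cos(\pi\lambda_i/k)|z_j^{(i)}|$ for such $j$. So each of the $k$ rotation terms contributes $-\mu_i(z)/k$ to $\partial_{\lambda_i}\cA$. The last claim follows from \eqref{eqDisp}.
\end{proof}

\subsection{The quadratic part}
Write $\cV=\bigoplus_i\chi_i\otimes\C^{l+k}$. Then $q_\lambda=\bigoplus_iq'_{\lambda_i}$ for a single family $q'_\tau$ of Hermitian forms on $\C^{l+k}$, which is nonincreasing in $\tau$.

Apply the computation of Lemma \ref{lmCrit} with $\psi_1,\dots,\psi_l$ the identity. It shows that $q'_\tau$ is nondegenerate unless $\tau\in\Z$. For $\tau\in\Z$ the kernel is a complex line, on which $\partial_\tau q'_\tau$ is negative. Let $n_0$ be the complex dimension of a maximal negative definite subspace of $q'_0$. The corresponding dimension for $q'_\tau$ is then $n_0+j$ at an integer $\tau=j$, and $n_0+j+1$ for $j<\tau<j+1$.

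By monotonicity we can choose nested subspaces $W_0\subset W_1\subset\cdots$, with $W_j$ of dimension $n_0+j$, such that $q'_\tau$ is negative definite on $W_j$ for all $\tau\geq j$. For $m\in\Z^N$ with $0\leq m_i<k/2$, put
\begin{equation}\label{eqVm}
V_m=\bigoplus_i\chi_i\otimes W_{m_i}.
\end{equation}
These are nested complex representations, and $q_\lambda$ is negative definite on $V_m$ whenever $\lambda\geq m$ componentwise.

\subsection{A flow with bounded speed}
Let $t$ be a positive integer with $t+1<k/2$. Put $Q=(0,t)^N$ and $Q^+=[-1,t+1]^N$.

\begin{lm}\label{lmFlow}
There is a $G$-equivariant flow $\Psi_\tau$ on $\cV\times Q^+$ with the following properties.
\begin{enumerate}
\item The coordinate $\lambda$ moves with speed at most $1/\delta$ in the sup norm.
\item Over $Q$ we have $\frac{d}{d\tau}\cA\circ\Psi_\tau=-1$.
\item The flow preserves $\{0\}\times Q^+$.
\end{enumerate}
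\end{lm}
\begin{proof}
We claim there is an $\eta>0$ such that at every point of $\cV\times Q^+$,
\begin{equation}\label{eqAlt}
|\partial_v\cA|>\eta\qquad\text{or}\qquad|\partial_\lambda\cA|_\infty>\delta.
\end{equation}
On compact sets this follows from Lemma \ref{lmCrit}.

For a nonzero $v\in\ker q_\lambda$ we have $\partial_\lambda q_\lambda(v)=-\mu(z)\neq0$. By homogeneity and compactness there is thus an $\epsilon>0$ such that for all $v$ and $\lambda$, either $|\nabla q_\lambda(v)|\geq\epsilon|v|$ or $|\partial_\lambda q_\lambda(v)|_\infty\geq\epsilon|v|^2$. As $\nabla f$ is bounded, this gives \eqref{eqAlt} for large $|v|$.

Where $|\partial_v\cA|>\eta$, take the vector field $-\partial_v\cA/|\partial_v\cA|^2$. Where $|\partial_{\lambda_i}\cA|>\delta$, take $-(\partial_{\lambda_i}\cA)^{-1}\partial_{\lambda_i}$. Glue these with an invariant partition of unity. Multiply the result by a function of $\lambda$ with values in $[0,1]$ which equals $1$ on $Q$ and vanishes near $\partial Q^+$.

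The resulting field is bounded, so its flow is complete, and it satisfies (a) and (b). Since the $\chi_i$ are nontrivial, $\{0\}\times Q^+$ is the fixed locus of $G$. This gives (c).
\end{proof}

\section{Euler classes and monomial ideals}\label{secEuler}
\subsection{The cohomology theory}
For an $MU$-module spectrum $E$ and a pair of $G$-spaces, write
\[
E_G^*(Z,Z')=E^*(EG\times_GZ,\,EG\times_GZ').
\]
This is a module over $MU^*(BG)$, and complex representations have Thom isomorphisms. Let $e_i\in MU^2(BG)$ be the Euler class of $\chi_i$. We write $\be^m=\prod_ie_i^{m_i}$.

\begin{lm}\label{lmE}
Under the hypothesis of Theorem \ref{tmEq}, there is an $MU$-module spectrum $E$ with the following properties.
\begin{enumerate}
\item $R:=E^*(BG)$ is a graded Noetherian quotient ring of $MU^*(BG)$.
\item There is a ring homomorphism $R\to\cO$ taking each $e_i$ to an element of valuation $a_i$.
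\end{enumerate}
\end{lm}
\begin{proof}
By the theorems of Lazard and Quillen, $MU_*=\Z[\alpha_1,\alpha_2,\dots]$ with $\deg\alpha_j=2j$, and this ring carries the universal formal group law; see \cite{Ra}. The ring $MU^*(BG)$ consists of homogeneous power series over $MU_*$ in the Euler classes $\xi_1,\dots,\xi_r$ of the coordinate characters. We have $e_i=[\chi_i](\xi)$.

The law $F$ is classified by a homomorphism $MU_*\to\cO$. Replace the images of the $\alpha_j$ with $j>D$ by zero. This changes the series $[\chi_i]$ only in degrees greater than $D$. As $x\in\fm^r$, it does not change $\val([\chi_i](x))$ once $D$ is large.

Let $E=MU/(\alpha_{D+1},\alpha_{D+2},\dots)$. This is an $MU$-module with $\pi_*E=\Z[\alpha_1,\dots,\alpha_D]$ \cite[Ch.~V]{EKMM}. So $R$ is the ring of homogeneous power series in $\xi_1,\dots,\xi_r$ over $\Z[\alpha_1,\dots,\alpha_D]$, which is graded Noetherian. The substitution $\xi\mapsto x$ converges since $\K$ is complete, and it gives (b).
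\end{proof}

No ring structure on $E$ will be needed.

\subsection{A uniform bound on torsion}
For the rest of this section assume $b\in\Q^N_{>0}$. Let $P=\Z[u_1,\dots,u_N]$, and map it to $R$ by $u_i\mapsto e_i$. For $c\in\R$ let
\[
I_c=\big(u^m:\ \langle b,m\rangle\geq c\big)\subset P.
\]

\begin{lm}\label{lmTor}
There is an integer $\kappa$ such that $\be^{\kappa\one}$ annihilates $\Tor_j^P(I_c,R)$ for all $1\leq j\leq N$ and all $c$.
\end{lm}
\begin{proof}
Let $n_1$ be a common denominator of the $b_i$. Every $I_c$ equals $I_{n'/n_1}$ for some integer $n'\geq0$. The sum $\mathcal I=\bigoplus_{n'\geq0}I_{n'/n_1}$ is the semigroup ring of the lattice points in a rational polyhedral cone. By Gordan's lemma it is a quotient of a polynomial ring $P[y]$ in finitely many variables.

Resolve $\mathcal I$ by finitely generated free $P[y]$-modules. These are flat over $P$. Hence $\Tor_j^P(\mathcal I,R)$ is the homology of a complex of finitely generated $R[y]$-modules, and so it is finitely generated over $R[y]$.

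After inverting $u_1\cdots u_N$, each $I_c$ becomes free of rank one. So for $j\geq1$ every element of $\Tor_j^P(\mathcal I,R)$ is killed by a power of $\be^{\one}$. By finite generation one power suffices.
\end{proof}

\subsection{The staircase}
Let $V_m$ be as in \eqref{eqVm}. Its Euler class is $\be^{n_0\one+m}$. Fix $c$ with $c\leq t\min_ib_i$, and a radius $\varrho>0$. With floors and ceilings taken componentwise, define
\begin{align*}
\Omega&=\{\lambda\in Q:\ \langle b,\lceil\lambda\rceil\rangle\geq c\},\\
Z&=\{(v,\lambda):\ \lambda\in\overline Q,\ v\in V_{\lfloor\lambda\rfloor},\ |v|\leq\varrho\},\\
Z'&=\{(v,\lambda)\in Z:\ |v|=\varrho\ \text{ or }\ \lambda\notin\Omega\}.
\end{align*}
The set $\Omega$ is open, and it is a union of open cells of the unit cubical lattice. The pair $(Z,Z')$ is compact. Restriction to $v=0$ gives a map
\[
\Theta_Z:E_G^*(Z,Z')\to E^*_G(\overline Q,\partial Q)=R^{*-N}.
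\]

\begin{lm}\label{lmStair}
We have $\be^{N\kappa\one}\cdot\operatorname{im}\Theta_Z\subset\be^{n_0\one}\,I_{c-|b|}\,R$.
\end{lm}
\begin{proof}
Filter $Z$ by the preimages of the skeleta of $\overline Q$. An open cell $\sigma\subset\Omega$ contributes a suspension of the Thom space of $V_{\lfloor\sigma\rfloor}$. So the first page of the spectral sequence is the free $R$-module on Thom classes $\theta_\sigma$, one for each $\sigma\subset\Omega$.

If $\sigma'$ is a face of $\sigma$ then $V_{\lfloor\sigma\rfloor}\subset V_{\lfloor\sigma'\rfloor}$, and $\theta_{\sigma'}$ restricts to $\be^{\lfloor\sigma'\rfloor-\lfloor\sigma\rfloor}\theta_\sigma$. The first page with its differential is therefore $C\otimes_PR$, where
\[
C=\bigoplus_{\sigma\subset\Omega}P\cdot u^{\lfloor\sigma\rfloor}\sigma^*
\]
is a subcomplex of the compactly supported cellular cochains of $\Omega$ with coefficients in $P$.

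The part of $C$ of multidegree $m$ is the compactly supported cochain complex of
\[
\Omega_m=\Omega\cap\prod_i\big(0,\min\{t,m_i+1\}\big).
\]
If $\Omega_m$ is nonempty, it contains the top unit cube of this box. It is star-shaped about any point of that cube, since $\lceil\lambda\rceil$ does not decrease along a segment towards it. Its compactly supported cohomology is then $\Z$, in degree $N$.

As $c\leq t\min_i b_i$, the set $\Omega_m$ is nonempty exactly when $\langle b,m+\one\rangle\geq c$. Thus $C$ is a free resolution of $I_{c-|b|}$, and the $j$th column of the second page is $\Tor^P_{N-j}(I_{c-|b|},R)$.

By Lemma \ref{lmTor}, $\be^{\kappa\one}$ kills the columns $0,\dots,N-1$. So $\be^{N\kappa\one}$ maps $E_G^*(Z,Z')$ into the last step of the filtration. That step is spanned by the classes $\theta_\sigma$ of the $N$-dimensional cells. For these,
\[
\Theta_Z(\theta_\sigma)=\pm\be^{n_0\one+\lfloor\sigma\rfloor}\qquad\text{and}\qquad\langle b,\lfloor\sigma\rfloor\rangle\geq c-|b|.\qedhere
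\]
\end{proof}

\section{Proof of Theorem \ref{tmMain}}\label{secProof}
\begin{proof}[Proof of Theorem \ref{tmEq}]
Suppose $\varphi$ displaces $T(a)$. Choose $\delta>0$ so that $\varphi$ displaces $T(a')$ whenever $|a'-a|_\infty\leq2\delta$. Then choose a small $\epsilon>0$ and a rational $b$ with $|b-a|_\infty\leq\delta$ such that
\begin{equation}\label{eqEps}
(1-\epsilon)b_i\leq a_i\leq(1+\epsilon)b_i,\qquad(1+\epsilon)|b|<(1-\epsilon)(|b|+\delta).
\end{equation}
Condition \eqref{eqDisp} holds. Fix $E$ and $R$ as in Lemma \ref{lmE}, $\kappa$ as in Lemma \ref{lmTor}, and $B$ as in \eqref{eqSplit}.

Let $s$ be a positive integer. None of the preceding choices depends on it. Put
\[
c_0=s|b|-B,\qquad c_1=c_0+\delta s.
\]
Choose $t\geq2s+1$ with $t\min_ib_i\geq c_1$, and then $k>2(t+1)$ with $l+k$ odd. For an open set $U\subset Q$ and a level $c$, consider the pair
\[
\cP(c,U)=\big(\cV\times Q^+,\ \{\cA\leq c\}\cup\{\lambda\notin U\}\big).
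\]
It contains the pair $\{0\}\times(Q^+,Q^+\setminus Q)$. Let $J(c,U)\subset R$ be the image of the restriction map
\[
E_G^*(\cP(c,U))\to E_G^*(Q^+,Q^+\setminus Q)=R^{*-N}.
\]

\emph{Step 1: a class at level $c_0$.} Let $\lambda_*=(s+\frac12)\one$, and split $\cV=V^-\oplus V^+$ into the negative and positive eigenspaces of $q_{\lambda_*}$. The Euler class of $V^-$ is $\be^{(n_0+s+1)\one}$. Let $U\subset(s,s+1)^N$ be an open cube about $\lambda_*$, so small that $q_\lambda$ is positive on $V^+$ for $\lambda\in U$.

If $\lambda\in U$ and $\cA(v,\lambda)\leq c_0$, then $q_\lambda(v)<0$ by \eqref{eqSplit}, and so $v\notin V^+$. Projection along $V^+$ thus gives a map of pairs
\[
\cP(c_0,U)\to(V^-,V^-\setminus0)\times(Q^+,Q^+\setminus U).
\]
Pulling back the Thom class shows that
\[
\be^{(n_0+s+1)\one}\in J(c_0,U).
\]

\emph{Step 2: raising the level.} Every point of $U$ is at distance greater than $s$ from $Q^+\setminus Q$. In time $\delta s$ the flow of Lemma \ref{lmFlow} moves $\lambda$ by at most $s$. So a trajectory of duration $\delta s$ which ends over $U$ lies entirely over $Q$, and $\cA$ drops by $\delta s$ along it. Hence $\Psi_{\delta s}$ is a map of pairs $\cP(c_1,Q)\to\cP(c_0,U)$.

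For $0\leq\tau\leq\delta s$, the maps $\Psi_\tau$ send $\{0\}\times(Q^+,Q^+\setminus Q)$ to $\{0\}\times(Q^+,Q^+\setminus U)$. They form a homotopy starting at the inclusion. Therefore
\[
J(c_0,U)\subset J(c_1,Q).
\]

\emph{Step 3: comparison with the staircase.} Form $(Z,Z')$ with $c=c_1-B$. On $Z$ we have $q_\lambda(v)\leq0$. If $\lambda\in Q\setminus\Omega$ then $\langle b,\lambda\rangle<c_1-B$, so $\cA\leq c_1$ on the part of $Z$ over $\lambda$. For $\varrho$ large we also have $\cA\leq c_1$ on the part of $Z$ where $|v|=\varrho$. Thus $(Z,Z')\subset\cP(c_1,Q)$, and so $J(c_1,Q)\subset\operatorname{im}\Theta_Z$.

The three steps and Lemma \ref{lmStair} give
\[
\be^{(N\kappa+n_0+s+1)\one}\in\be^{n_0\one}\,I_{c_1-B-|b|}\,R.
\]
Apply the homomorphism $R\to\cO$, take valuations, and cancel the contribution of $\be^{n_0\one}$. By \eqref{eqEps} we obtain
\[
(N\kappa+s+1)(1+\epsilon)|b|\ \geq\ (1-\epsilon)\big(s(|b|+\delta)-2B-|b|\big).
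\]
For large $s$ this contradicts the last inequality of \eqref{eqEps}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tmMain}]
Since $\Delta$ has a smooth vertex, the map $\Z^N\to\Z^n$ defined by the $\nu_i$ is surjective. Its kernel is a direct summand $\Z^r$, and it is the cocharacter lattice of the torus $G$ by which we reduce. The solutions of the second equation in \eqref{eqBal} are therefore the tuples $e_i=[\chi_i](x)$ with $x\in\fm^r$. We have $L(u)=T(a)/G$ with $a_i=\ell_i(u)$.

A compactly supported Hamiltonian on $M_\Delta$ lifts to the level set of the moment map of $G$. The lift extends to a compactly supported invariant Hamiltonian on $\C^N$, whose flow on the level set covers the given flow. A displacement of $L(u)$ thus gives an invariant displacement of $T(a)$. This is excluded by Theorem \ref{tmEq}.

Now suppose $L(u)\times S^1$ is displaceable in $M_\Delta\times T^*S^1$. The Hamiltonian has compact support, so $L(u)$ times the equator is displaceable in $M_\Delta\times S^2$ whenever the area of the sphere is large. Take this area to be $2j\ell_1(u)$ for a large integer $j$, and assign $e_1^j$ to both new facets. The product is then an $F$-balanced toric fibe r, and we have a contradiction as before.
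\end{proof}

\section{Computations and applications}\label{secApp}
\subsection{Balanced fibers}
In a suitable basis $\epsilon_1,\dots,\epsilon_{d+1}$, the normals of $\overline X_{p,d}$ are
\[
\nu_{x_j}=\epsilon_j\ \ (1\leq j\leq d),\qquad \nu_{x_0}=p\epsilon_{d+1}-\sum_{j=1}^d\epsilon_j,\qquad \nu_y=\epsilon_{d+1},\qquad\nu_{y'}=-\epsilon_{d+1},
\]
where $y'=Y-y$. The second equation in \eqref{eqBal} says that all the $e_{x_j}$ equal a single element $x$, and that
\begin{equation}\label{eqRel}
[p](x)+_Fe_y=e_{y'}.
\end{equation}
For $X_{p,d}$ the right side is $0$.

At $L_s$ we have $y'>y(s)$. Recall that $\val(x+_Fx')=\val(x)$ whenever $\val(x)<\val(x')$, and that inversion in $\fm_F$ preserves $\val$. We obtain the following.

\begin{lm}\label{lmCrit2}
Suppose $\K$ has value group $\R$. The torus $\prod_jL_{s_j}$ is $F$-balanced, in $M$ or in $\overline M$, if and only if there are $x^{(j)}\in\fm$ with
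\[
\val(x^{(j)})=s_j\qquad\text{and}\qquad\val([p](x^{(j)}))=y(s_j).
\]
The ``only if'' direction holds for any $\K$.\qed
\end{lm}

Any valued field has a complete extension with value group $\R$. We use this without further comment. We also use that the $p$-adic valuation may be rescaled by any positive number.

\subsection{Vanishing of Lagrangian Floer cohomology}
\begin{lm}\label{lmHF}
Let $L=\prod_jL_{s_j}$ with all $s_j>1$. Then $L$ has property \ref{itBulk} of Definition \ref{dfInv}. If the numbers $\gamma_j=\gamma(s_j)$ are not all equal, it also has property \ref{itHF}.
\end{lm}
\begin{proof}
We have $s_j<y(s_j)<y'$. So the facets closest to the fiber are the $x$-facets of the factors with smallest $s_j$. Their normals are linearly independent over $\Q$, and therefore the first leading term equation of \cite{FOOO2} has no solution with nonzero complex entries. By \cite{FOOO2}, no bulk deformed potential then has a critical point at this fiber, and the Floer cohomology vanishes. This proves \ref{itBulk}.

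As $\overline M$ is toric Fano, the Floer cohomology of $L$ is defined over $\Z$ \cite{FOOO3}. We use the computation of Cho and Oh \cite{CO}. For a local system $\rho$, put $z_i=T^{\ell_i}\rho(\nu_i)$. The differentials of the generators of degree one are, up to sign, the components of $\sum_iz_i\nu_i$ times the unit. It suffices to show that the ideal generated by these components contains $1$.

Modulo this ideal, in the $j$th factor we have $pz_{x_0}=z_{y'}-z_y$. So $p\equiv T^{\gamma_j}w_j$ for some $w_j\in\Lambda_{\bk,0}^\times$. If $\gamma_j\neq\gamma_{j'}$, the ideal contains $T^{\gamma_j}w_j-T^{\gamma_{j'}}w_{j'}$, which is invertible in $\Lambda_{\bk}$.
\end{proof}

\subsection{Vanishing of local symplectic cohomology}
We use the following facts from \cite{Gr}. Let $H_L$ be $0$ on $L$ and $\infty$ elsewhere.
\begin{enumerate}
\item $SH^*(M|L)$ is the reduced Floer cohomology $\overline{HF}^*(H_L)$. It can be computed from any increasing sequence of dissipative Hamiltonians converging to $H_L$ \cite[Theorem 3.3]{Gr}.
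\item It is a normed unital algebra, and it receives a unital map from $H^*(M)$ \cite[Theorem 2.1]{Gr}. In particular it vanishes if and only if $\|1\|=0$.
\item For a constant $a\geq0$, the continuation map from $H_L$ to $H_L+a$ is a bijection which multiplies norms by $\exp(-a)$.
\end{enumerate}
These are stated in \cite{Gr} over a field. Since $M$ is monotone, all counts are integers, and the construction is the same over any commutative ring with the trivial norm.

\begin{lm}\label{lmSH}
Let $L=\prod_jL_{s_j}$, where $d_j>p$ for all $j$ and the $\gamma_j$ are not all equal. Then $L$ has property \ref{itSH} of Definition \ref{dfInv}.
\end{lm}
\begin{proof}
Let $\ell$ be one of the functions $x_0$ or $y$ on one of the factors. Let $D$ be the divisor where $\ell$ vanishes, and $a$ the value of $\ell$ on $L$. The flow $g_\tau$ of $\ell$ is a circle action by isometries of the toric K\"ahler metric. This metric has bounded geometry, since it is asymptotically conical on each factor.

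Seidel's change of variables \cite{Se} identifies the Floer complex of $H$ with that of $\ell+H\circ g_\tau^{-1}$. We lift it to cappings so that the constant loops in $D$ keep their constant cappings. It then preserves action. It also preserves dissipativity: it is an isometry of the Gromov metrics of \cite[\S5]{Gr}, and it preserves energy.

The change of variables carries a sequence increasing to $H_L$ to a sequence increasing to $H_L+a$. By (a) it induces an isometry $S:\overline{HF}^*(H_L)\to\overline{HF}^*(H_L+a)$. Let $\sigma_\ell$ be the continuation map of (c) followed by $S^{-1}$. This is an additive endomorphism of $SH^*(M|L)$, and
\begin{equation}\label{eqNorm}
\|\sigma_\ell(\zeta)\|=\exp(-a)\,\|\zeta\|\qquad\text{for all }\zeta.
\end{equation}

The same two maps, for a Hamiltonian with small gradient, give an endomorphism of $H^*(M;\Lambda_{\bk})$. Its value at $1$ is the Seidel element of the circle action. Since both maps commute with continuation, $\sigma_\ell(1)$ is the image of this element.

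The Seidel element is $\pm PD[D]$. This is \cite[Theorem 1.10]{MT} for closed manifolds, and it is proven in \cite{Ri} for toric negative line bundles. The computation is valid over $\Z$. Indeed, using split data we may work in a single factor. The element has degree two, and the minimal Chern number $d_j+1-p$ is at least two. So only solutions of zero energy contribute. These are the constant ones in $D$, and they are regular because the normal weight of the action is one.

In the $j$th factor we have $PD[D_y]=-p\,PD[D_{x_0}]$. Thus $\sigma_y(1)=\pm\sigma_{x_0}(p\cdot1)$, and \eqref{eqNorm} gives
\[
\|p\cdot1\|=\exp(-\gamma_j)\,\|1\|.
\]
This holds for every $j$, and the $\gamma_j$ are not all equal. So $\|1\|=0$.

A twisting multiplies each Seidel element by a unit of $\Lambda_{\bk,0}$. This does not affect any norm.
\end{proof}

\subsection{Proofs of the applications}
\begin{proof}[Proof of Theorem \ref{tmK}]
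Here $y(s)=(5s-3)/2$ and $\gamma(s)=3(s-1)/2$. Since $\gamma(s)\neq\gamma(s')$, the torus is homologically invisible by Lemmas \ref{lmHF} and \ref{lmSH}.

Put $w=(s'-3)/2\geq0$. Let $\K$ be an extension of $\Q_2$ with value group $\R$, normalized by $\val(2)=s+w$. Choose $\beta\in\cO$ of valuation $w$, and let $F(x,x')=x+x'+\beta xx'$. Then
\[
[2](x)=x(2+\beta x).
\]

For the second factor take any $x'$ of valuation $s'$. Then $\val(\beta x')<\val(2)$, so
\[
\val([2](x'))=2s'+w=y(s').
\]

For the first factor we take a point close to the $2$-torsion point $-2/\beta$. Choose $\zeta$ of valuation $\gamma(s)$, and put $x=(\zeta-2)/\beta$. We have
\[
\gamma(s)-\val(2)=(s-s')/2>0.
\]
Hence $\val(x)=s$, and $[2](x)=x\zeta$ has valuation $y(s)$. Lemma \ref{lmCrit2} and Theorem \ref{tmMain} complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tmHeight}]
For $j=0,\dots,h$ put
\[
d_j=p^{h+1}+j,\qquad s_j=1+\frac{p^{h+1}-p}{j+1}.
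\]
Then $y(s_j)=p^hs_j$ in the $j$th factor. The $s_j$ are distinct and greater than $1$, and the numbers $\gamma_j=(p^h-1)s_j$ are distinct. So $L=\prod_jL_{s_j}$ is homologically invisible by Lemmas \ref{lmHF} and \ref{lmSH}.

The Honda formal group law over $\mathbb F_p$ has $[p](x)=x^{p^h}$. So over a valued field of characteristic $p$, any elements of valuations $s_j$ satisfy the condition of Lemma \ref{lmCrit2}. By Theorem \ref{tmMain}, $L$ is not stably displaceable.

Now suppose $L$ is $F$-balanced, with elements $x^{(j)}$. Since $\val([p](x^{(j)}))>\val(x^{(j)})$, the residue characteristic is $p$. Suppose the reduction of $F$ has height $h'<h$. By Weierstrass preparation, $[p]$ is a unit times a distinguished polynomial of degree $p^{h'}$. Its roots in $\overline\K$ form a $p$-group of order at most $p^{h'}$.

The roots of valuation at least any given number form a subgroup. So the nonzero roots have at most $h'$ distinct valuations, and some $s_j$ is not among them. For this $j$, every root $\zeta$ satisfies $\val(x^{(j)}-\zeta)\leq s_j$. Hence
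\[
\val([p](x^{(j)}))\leq p^{h'}s_j<y(s_j),
\]
which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tmRay}]
Let $F$ be the additive group. For $s>1$ take a $p$-adic field with $\val(p)=\gamma(s)$. For $s=1$ take a field of residue characteristic zero. In either case any $x$ of valuation $s$ has $\val(px)=y(s)$. So $L_s$ is non-displaceable in $X_{p,d}$ and in $\overline X_{p,d}$. Property \ref{itBulk} for $s>1$ is given by Lemma \ref{lmHF}.

For the other fibers we use McDuff's probes \cite{McD}. A probe is a segment which enters the polyhedron through the interior of a facet, in an integrally transverse direction. Fibers less than halfway along a probe are displaceable.

If $x_i<x_j$ at a fiber, use the probe which increases $x_i$ and decreases $x_j$ at unit speed. It has length $x_i+x_j$, and the fiber is at distance $x_i$ from its start.

The remaining fibers are the $L_s$ with $s<1$, and for these $y(s)<s$. Use the probe which increases $y$ and $x_0,\dots,x_{p-1}$ at unit speed. It starts in the interior of the facet $y=0$, and it has infinite length.
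\end{proof}

\begin{rem}
Theorem \ref{tmMain} is a sufficient condition, and we have not proven a converse. Likewise, the last assertion of Theorem \ref{tmHeight} concerns the reach of that theorem only.

The first open case arises in $X_{2,4}\times X_{2,4}$. Let $1\leq s'<3$ and $s>s'$. Then $y(s')<2s'$, and $[2](x)=2x+O(x^2)$ for any $F$. So balancing the second factor forces $\val(2)=\gamma(s')<s'$. Balancing the first then forces $\gamma(s)=\gamma(s')$, which is false. Hence no formal group balances $L_s\times L_{s'}$, and the threshold $3$ in Theorem \ref{tmK} is sharp for our method. Each factor is non-displaceable by Theorem \ref{tmRay}. We do not know whether the product is.
\end{rem}

\begin{thebibliography}{FOOO3}
\bibitem[AB]{AB} M. Abouzaid and A. Blumberg, \emph{Arnold conjecture and Morava K-theory}, arXiv:2103.01507.
\bibitem[AMS]{AMS} M. Abouzaid, M. McLean and I. Smith, \emph{Complex cobordism, Hamiltonian loops and global Kuranishi charts}, arXiv:2110.14320.
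\bibitem[ABM]{ABM} M. Abreu, M. S. Borman and D. McDuff, \emph{Displacing Lagrangian toric fibers by extended probes}, Algebr. Geom. Topol. 14 (2014).
\bibitem[AK]{AK} P. Albers and J. Kang, \emph{Rabinowitz Floer homology of negative line bundles and Floer Gysin sequence}, Adv. Math. 431 (2023).
\bibitem[Al]{Al} S. Allais, \emph{On periodic points of Hamiltonian diffeomorphisms of $\C P^d$ via generating functions}, J. Symplectic Geom. 20 (2022).
\bibitem[CO]{CO} C.-H. Cho and Y.-G. Oh, \emph{Floer cohomology and disc instantons of Lagrangian torus fibers in Fano toric manifolds}, Asian J. Math. 10 (2006).
\bibitem[DG]{DG} A. Dickstein and Y. Ganor, \emph{Relative symplectic cohomology in complex projective spaces}, arXiv:2606.17370.
\bibitem[EKMM]{EKMM} A. Elmendorf, I. Kriz, M. Mandell and J. P. May, \emph{Rings, modules, and algebras in stable homotopy theory}, Amer. Math. Soc., 1997.
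\bibitem[EP]{EP} M. Entov and L. Polterovich, \emph{Rigid subsets of symplectic manifolds}, Compos. Math. 145 (2009).
\bibitem[FOOO1]{FOOO1} K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono, \emph{Lagrangian Floer theory on compact toric manifolds I}, Duke Math. J. 151 (2010).
\bibitem[FOOO2]{FOOO2} K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono, \emph{Lagrangian Floer theory on compact toric manifolds II: bulk deformations}, Selecta Math. 17 (2011).
\bibitem[FOOO3]{FOOO3} K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono, \emph{Lagrangian Floer theory over integers: spherically positive symplectic manifolds}, Pure Appl. Math. Q. 9 (2013).
\bibitem[Gi]{Gi} A. Givental, \emph{A symplectic fixed point theorem for toric manifolds}, The Floer memorial volume, Birkh\"auser, 1995.
\bibitem[Gr]{Gr} Y. Groman, \emph{Floer theory and reduced cohomology on open manifolds}, Geom. Topol. 27 (2023); arXiv:1510.04265.
\bibitem[HP]{HP} A. Hirschi and N. Porcelli, \emph{Lagrangian intersections and cuplength in generalised cohomology theories}, arXiv:2211.07559.
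\bibitem[McD]{McD} D. McDuff, \emph{Displacing Lagrangian toric fibers via probes}, Low-dimensional and symplectic topology, Proc. Sympos. Pure Math. 82, 2011.
\bibitem[MT]{MT} D. McDuff and S. Tolman, \emph{Topological properties of Hamiltonian circle actions}, Int. Math. Res. Pap. (2006).
\bibitem[MN]{MN} H. Munkholm and M. Nakaoka, \emph{The Borsuk--Ulam theorem and formal group laws}, Osaka J. Math. 9 (1972).
\bibitem[Ra]{Ra} D. Ravenel, \emph{Complex cobordism and stable homotopy groups of spheres}, Academic Press, 1986.
\bibitem[Ri]{Ri} A. Ritter, \emph{Circle actions, quantum cohomology, and the Fukaya category of Fano toric varieties}, Geom. Topol. 20 (2016).
\bibitem[Se]{Se} P. Seidel, \emph{$\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings}, Geom. Funct. Anal. 7 (1997).
\bibitem[Th]{Th} D. Th\'eret, \emph{Rotation numbers of Hamiltonian isotopies in complex projective spaces}, Duke Math. J. 94 (1998).
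\bibitem[Va]{Va} U. Varolgunes, \emph{Mayer--Vietoris property for relative symplectic cohomology}, Geom. Topol. 25 (2021).
\bibitem[Ve]{Ve} S. Venkatesh, \emph{The quantitative nature of reduced Floer theory}, Adv. Math. 383 (2021).
\bibitem[Wo]{Wo} C. Woodward, \emph{Gauged Floer theory of toric moment fibers}, Geom. Funct. Anal. 21 (2011).
\end{thebibliography}
\end{document}
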